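\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{spinethm}{Theorem \ref{thm:spine}}
\newtheorem*{collthm}{Theorem \ref{thm:collapsible}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
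\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\id}{id}

\title{The homeomorphism problem for 3-complexes is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether two finite 3-dimensional simplicial complexes are homeomorphic. The problem was known to be decidable in dimension two and undecidable in dimension four. Our first examples are spines of trisections, that is, triples of handlebodies with a common boundary. It follows that equivalence of trisection diagrams of a fixed large genus is undecidable, in both the orientable and non-orientable settings. We also show that the homeomorphism problem is undecidable for collapsible 3-complexes in $\R^4$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the homeomorphism problem for finite simplicial complexes of dimension three. The \emph{homeomorphism problem} for a class of complexes asks for an algorithm that decides whether two given members of the class are homeomorphic. A single complex $K$ is \emph{unrecognizable} in the class if no algorithm decides which members are homeomorphic to $K$.

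Finite 2-complexes were classified by Whittlesey \cite{Whi}, and their homeomorphism problem is equivalent to graph isomorphism \cite{OWW}. Markov \cite{Mar} showed that the problem is undecidable in dimension four and above, even for manifolds; see also \cite{BHP,Gor}. In dimension three, geometrization yields an algorithm for closed oriented manifolds \cite{Kup}. To our knowledge, the problem for general 3-complexes has remained open. We settle it with the following two theorems.

\begin{spinethm}
For every sufficiently large $n$, there is a union of three genus $5n$ handlebodies along their common boundary which is unrecognizable among all such unions. In particular, the homeomorphism problem for finite $d$-dimensional simplicial complexes is decidable if and only if $d\le 2$.
\end{spinethm}

\begin{collthm}
There is a collapsible 3-dimensional polyhedron in $\R^4$ which is unrecognizable among collapsible 3-dimensional polyhedra in $\R^4$.
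\end{collthm}

Both theorems hold for topological and for PL homeomorphism. Some comparisons may help to place them.
\begin{enumerate}
\item A union of \emph{two} orientable handlebodies along their boundary is a closed orientable 3-manifold. So the problem passes from decidable to undecidable when one adds a third sheet along a single surface.
\item Undecidability for fundamental groups does not by itself give Theorem \ref{thm:spine}. Every finitely presented group is already the fundamental group of a 2-complex.
\item In Markov's theorem, and in Theorem \ref{thm:spine}, the spaces are distinguished by their fundamental groups. In Theorem \ref{thm:collapsible}, every input is contractible.
\end{enumerate}

The starting point is the principle behind Miller and Naylor's treatment of trisection diagrams \cite{MN}. Every diffeomorphism of the boundary of a 4-dimensional 1-handlebody extends over its interior. This is due to Laudenbach and Po\'enaru \cite{LP} in the orientable case and to Miller and Naylor in the non-orientable case. Hence a trisected closed 4-manifold is determined by a 3-complex, the \emph{spine} of the trisection. One may therefore try to carry out Markov's construction on spines.

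The difficulty is that a 4-manifold has many spines. Markov performs surgery on loops, and uses the fact that homotopic loops in a 4-manifold are isotopic. The uniqueness theorem for trisections then matches the resulting spines only after stabilization, and it gives no computable bound on the number of stabilizations. We show that, for loops in a suitable position, no stabilization is needed. As in the first step of \cite{LP} and \cite{MN}, operations on the fundamental group are realized by sliding the feet of 1-handles. Here the slides must extend over three handlebodies in a compatible way.

Several ingredients come from earlier work. Trisections of manifolds obtained by surgery on a loop were studied by Aranda \cite{Ara} and by Aranda and Zupan \cite{AZ}, and the diagrams in Section \ref{sec:surgery} are of their type. The group theory is due to Adian, Rabin and Mihailova. The closest undecidability result that we know is that of Dunfield, Kegel, Li and Ren \cite{DKLR}, who show that the trisection genus and the Kirby--Thompson invariant of a 4-manifold are uncomputable. Those invariants are minima over all trisections of a manifold, whereas we need to control the homeomorphism type of one given spine.

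\subsection*{Organization}
\begin{enumerate}
\item[\S\ref{sec:background}:] We recall trisection diagrams, spines and disk-pushing maps.
\item[\S\ref{sec:isotopy}:] We prove a double coset theorem for surface braids. It replaces general position in Markov's argument.
\item[\S\ref{sec:markov}:] We prove Theorem \ref{thm:spine}, and deduce that equivalence of trisections is undecidable.
\item[\S\ref{sec:collapsible}:] We use bridge trisections to prove Theorem \ref{thm:collapsible}.
\end{enumerate}

\section{Background: spines and disk-pushing maps}\label{sec:background}

We pass freely between the smooth and PL categories for manifolds of dimension at most three.

\begin{definition}
A \emph{cut system} on a closed connected surface $\Sigma$ is a family $\alpha$ of disjoint two-sided simple closed curves along which $\Sigma$ compresses to a sphere. It determines a handlebody $H_\alpha$ with boundary $\Sigma$. A \emph{trisection diagram} $\D=(\Sigma;\alpha,\beta,\gamma)$ consists of three cut systems, any two of which form a Heegaard diagram for a connected sum of $k$ $S^2$-bundles over $S^1$, for some fixed $k\geq 0$. Its \emph{genus} is the number of curves in $\alpha$, and its \emph{spine} is the 3-complex
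\[Y(\D)=H_\alpha\cup_\Sigma H_\beta\cup_\Sigma H_\gamma.\]
Two diagrams are \emph{equivalent} if some diffeomorphism between their surfaces extends over each of the three pairs of corresponding handlebodies.
\end{definition}

This is the usual relation generated by diffeomorphisms and handle slides. Equivalent diagrams have PL homeomorphic spines.

\begin{theorem}[\cite{GK,LP,MN}]\label{thm:background}\leavevmode
\begin{enumerate}
\item[(a)] A diagram $\D$, orientable or not, determines a closed smooth 4-manifold $X(\D)$, which $Y(\D)$ divides into three 1-handlebodies. This gives a bijection between equivalence classes of diagrams and diffeomorphism classes of trisected 4-manifolds.
\item[(b)] Every closed connected oriented smooth 4-manifold has a diagram. Any two of its diagrams become equivalent, preserving orientation, after connected sums with copies of the standard genus three diagram of $S^4$.
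\end{enumerate}
\end{theorem}

By van Kampen's theorem, $X(\D)$ and $Y(\D)$ both have fundamental group $\pi_1(\Sigma)/\ncl{\alpha,\beta,\gamma}$.

\begin{example}\label{ex:standard}
Let $\St_n$ be the connected sum of $n$ copies of each of the following: the genus one diagram of $\CP$, the genus one diagram of $\CPbar$, and the standard genus three diagram of $S^4$. It has genus $5n$. The unrecognizable complex in Theorem \ref{thm:spine} will be $Y(\St_n)$.
\end{example}

Now let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$. For a union $A$ of disjoint disks in its interior, let $\Mod(\Sigma,A)$ be the group of isotopy classes of orientation-preserving diffeomorphisms that fix $A\cup\partial\Sigma$ pointwise. If $D$ is a further disk, there is an exact sequence \cite[Section 4.2]{FM}
\begin{equation}\label{eq:birman}
1\to \pi_1\big(UT(\Sigma\setminus A)\big)\to \Mod(\Sigma,A\cup D)\to \Mod(\Sigma,A)\to 1,
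\end{equation}
where $UT$ denotes the unit tangent bundle. The second map \emph{forgets} $D$. The first map \emph{pushes} $D$ around a framed loop, and it is natural with respect to forgetting disks of $A$. We fix the direction of pushing so that this map is a homomorphism.

We write $T_\kappa$ for the Dehn twist about a curve $\kappa$. The next lemma is standard; compare the description of eyeglass twists in \cite[Section 2]{Zup}.

\begin{lemma}\label{lem:pants}
Let $H$ be an oriented 3-manifold and let $R\subset\partial H$ be a pair of pants with boundary curves $d,e,\kappa$. Suppose that $\kappa$ bounds a properly embedded disk $\Delta\subset H$. Then $T_eT_d^{-1}T_\kappa^{-1}$ extends to a diffeomorphism of $H$ supported in any given neighborhood of $R\cup\Delta$.
\end{lemma}

\begin{proof}
Pushing the interior of $R\cup\Delta$ into $H$ gives an annulus with boundary $d\cup e$. A twist along this annulus restricts to $T_eT_d^{-1}$. A twist along $\Delta$ restricts to $T_\kappa^{-1}$.
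\end{proof}

\section{A 3-dimensional version of general position for loops}\label{sec:isotopy}

We will consider loops in a spine that consist of three arcs, one in each handlebody. Such a loop meets the central surface in three points. Each handlebody contains arc endpoints at only two of these points, so the third point can move freely as far as that handlebody is concerned. This section turns that observation into a statement about braids.

\begin{notation}\label{not:main}
Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$. Let $\alpha,\beta,\gamma$ be three finite families of simple closed curves in its interior, and set
\[G=\pi_1(\Sigma)/\ncl{\alpha,\beta,\gamma}.\]
Choose a disk $E$ in the interior of $\Sigma$ that misses all of the curves. In the interior of $E$, choose disjoint disks $D_1,D_2,D_3$ with boundaries $d_1,d_2,d_3$. Join them in a triangle by disjoint arcs in $E$:
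\[a \text{ from } d_1 \text{ to } d_2,\qquad b \text{ from } d_2 \text{ to } d_3,\qquad c \text{ from } d_3 \text{ to } d_1.\]
We use the following groups and maps.
\begin{itemize}
\item $B$ is the kernel of $\Mod(\Sigma,D_1\cup D_2\cup D_3)\to\Mod(\Sigma)$.
\item $P_i$ is the normal subgroup of $B$ consisting of the classes that become trivial when $D_i$ is forgotten. By \eqref{eq:birman}, these are the pushes of $D_i$ in the complement of the other two disks.
\item $\Pi\cong\pi_1(UT\Sigma)$ is the kernel of $\Mod(\Sigma,E)\to\Mod(\Sigma)$. It is a central extension of $\pi_1(\Sigma)$.
\item $t_i:B\to\Pi$ forgets the two disks other than $D_i$, and then applies the inverse of the isomorphism $\Mod(\Sigma,E)\to\Mod(\Sigma,D_i)$.
\item $\rho:\Pi\to G$ is the natural surjection, and $N=\ker\rho$.
\end{itemize}
A map that fixes $E$ also fixes each $D_i$. So we regard $\Pi$ as a subgroup of $B$, on which each $t_i$ is the identity. Note that $t_i(P_i)=\Pi$, and that $t_j(P_i)=1$ for $j\ne i$.
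\end{notation}

For $\phi\in B$, let $\ell(\phi)$ be the loop in $\Sigma$ formed by $\phi(a)$, $b$ and $c$, joined across the disks $D_i$.

\begin{lemma}\label{lem:loop}
If $\phi\in P_2$, then $\ell(\phi)$ represents $\rho(t_2(\phi))\in G$, up to conjugation and inversion.
\end{lemma}

\begin{proof}
The loop $\ell(\id)$ lies in $E$. An isotopy from the identity to $\phi$ that fixes $D_1\cup D_3$ drags the end of $a$ around the loop along which $D_2$ is pushed.
\end{proof}

Let $\kappa$ be one of the given curves. Choose an embedded arc from $d_i$ to $\kappa$ whose interior misses $\kappa$ and the three disks. Thickening it gives a pair of pants in the complement of the open disks, with boundary curves $d_i$, $\kappa$ and a third curve $e$. We call
\[\lambda_\kappa=T_eT_{d_i}^{-1}T_\kappa^{-1}\]
a \emph{lasso twist for $\kappa$ at $D_i$}. When $D_i$ is forgotten, $d_i$ becomes trivial and $e$ becomes parallel to $\kappa$. Thus $\lambda_\kappa\in P_i$. The image of $t_i(\lambda_\kappa)$ in $\pi_1(\Sigma)$ is conjugate to $\kappa^{\pm1}$ \cite[Section 4.2]{FM}.

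\begin{definition}\label{def:A}
Fix one lasso twist at $D_2$ for each curve of $\alpha$ and of $\beta$, and one at $D_1$ for each curve of $\gamma$. Define subgroups of $B$ by
\begin{align*}
A_\alpha&=\langle\, \Pi,\ P_3,\ \lambda_\kappa\ (\kappa\in\alpha)\,\rangle,\\
A_\beta&=\langle\, \Pi,\ P_1,\ \lambda_\kappa\ (\kappa\in\beta)\,\rangle,\\
A_\gamma&=\langle\, \Pi,\ P_2,\ \lambda_\kappa\ (\kappa\in\gamma)\,\rangle.
\end{align*}
\end{definition}

In each application, these three groups will extend over the three sheets of a complex.

\begin{theorem}\label{thm:cosets}
Let $\phi,\phi'\in P_2$, and suppose that $t_2(\phi)$ and $t_2(\phi')$ agree modulo $[N,\Pi]$. Then $\phi'=\psi\phi\chi$ for some $\psi\in A_\beta\cap A_\gamma$ and $\chi\in A_\alpha$.
\end{theorem}

The proof has two steps. We first show that the braiding of the disks around one another is irrelevant, and then we impose the relations of $G$. Write $\phi\sim\phi'$ if $\phi'\in(A_\beta\cap A_\gamma)\,\phi\,A_\alpha$. This is an equivalence relation on $B$. Set
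\[\delta(\phi)=t_2(\phi)\,t_1(\phi)^{-1}\in\Pi.\]

\begin{lemma}\label{lem:kernel}
If $\nu\in B$ and $t_1(\nu)=t_2(\nu)=1$, then $\nu\in(P_1\cap P_2)P_3$.
\end{lemma}

\begin{proof}
Let $\bar\nu$ be the image of $\nu$ in $\Mod(\Sigma,D_1\cup D_2)$. Since $t_1(\nu)=1$, the class $\bar\nu$ is the push of $D_2$ along an element of $\pi_1(UT(\Sigma\setminus D_1))$. Since $t_2(\nu)=1$, this element lies in the kernel of
\[\pi_1\big(UT(\Sigma\setminus D_1)\big)\to\pi_1(UT\Sigma).\]
By van Kampen's theorem, this kernel is normally generated by a meridian of the solid torus $UT(D_1)$.

Represent the meridian by a framed loop that runs from $D_2$ along $a$, once around $D_1$, and back. Let $\tau\in P_2$ be the push of $D_2$ along this loop. The loop is null-homotopic in $UT(\Sigma\setminus D_3)$, so $\tau$ becomes trivial when $D_1$ is forgotten. Hence $\tau\in P_1\cap P_2$.

Every framed loop in $\Sigma\setminus D_1$ can be homotoped off $D_3$. Therefore $\bar\nu$ is the image of a product of conjugates of $\tau^{\pm1}$ by elements of $P_2$. This product lies in the normal subgroup $P_1\cap P_2$, and it differs from $\nu$ by an element of $P_3$.
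\end{proof}

\begin{lemma}\label{lem:delta}
If $\phi,\phi'\in B$ and $\delta(\phi)=\delta(\phi')$, then $\phi\sim\phi'$.
\end{lemma}

\begin{proof}
The hypothesis says that $t_1$ and $t_2$ take the same value $x\in\Pi$ on $\phi^{-1}\phi'$. By Lemma \ref{lem:kernel}, we can write $\phi^{-1}\phi'x^{-1}=\mu\chi$ with $\mu\in P_1\cap P_2$ and $\chi\in P_3$. Then
\[\phi'=(\phi\mu\phi^{-1})\,\phi\,(\chi x).\]
The first factor lies in $P_1\cap P_2\subset A_\beta\cap A_\gamma$, and the last factor lies in $A_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cosets}]
On $P_2$ we have $\delta=t_2$, so $\delta$ maps $P_2$ onto $\Pi$. By Lemma \ref{lem:delta}, there is a function $f$ on $\Pi$ such that $f(\delta(\theta))$ is the $\sim$-class of $\theta$, for every $\theta\in B$. For $\psi\in A_\beta\cap A_\gamma$, we have $\psi\theta\sim\theta$ and $\delta(\psi\theta)=t_2(\psi)\,\delta(\theta)\,t_1(\psi)^{-1}$. Thus
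\begin{equation}\label{eq:invariance}
f\big(t_2(\psi)\,x\,t_1(\psi)^{-1}\big)=f(x)\qquad\text{for all }x\in\Pi.
\end{equation}
Taking $\psi\in\Pi$ shows that $f$ is invariant under conjugation. It follows that
\[N_0=\{y\in\Pi : f(xy)=f(x)\text{ for all }x\in\Pi\}\]
is a normal subgroup of $\Pi$. We claim that for each given curve $\kappa$, the group $N_0$ contains an element whose image in $\pi_1(\Sigma)$ is conjugate to $\kappa^{\pm1}$.

\medskip
\noindent\textbf{Case 1: $\kappa\in\alpha$.}
Given $x\in\Pi$, choose $\theta\in P_2$ with $t_2(\theta)=x$. Then $\theta\lambda_\kappa\sim\theta$ and $\delta(\theta\lambda_\kappa)=x\,t_2(\lambda_\kappa)$. So $t_2(\lambda_\kappa)\in N_0$.

\medskip
\noindent\textbf{Case 2: $\kappa\in\beta$.}
The twist $\lambda_\kappa$ lies in $A_\beta$ and in $P_2\subset A_\gamma$. Conjugation invariance and \eqref{eq:invariance} give $f(x\,t_2(\lambda_\kappa))=f(t_2(\lambda_\kappa)\,x)=f(x)$. So $t_2(\lambda_\kappa)\in N_0$.

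\medskip
\noindent\textbf{Case 3: $\kappa\in\gamma$.}
The twist $\lambda_\kappa$ lies in $A_\gamma$ and in $P_1\subset A_\beta$. Now \eqref{eq:invariance} gives $f(x\,t_1(\lambda_\kappa)^{-1})=f(x)$. So $t_1(\lambda_\kappa)\in N_0$.

\medskip
This proves the claim. Let $C$ be the kernel of $\Pi\to\pi_1(\Sigma)$. The claim implies that $N\subset N_0C$. Since $C$ is central and $N_0$ is normal, we obtain $[N,\Pi]\subset N_0$. Hence $f(t_2(\phi))=f(t_2(\phi'))$, which means that $\phi\sim\phi'$.
\end{proof}

\begin{remark}
The central subgroup $C$ records the framing of the loop. Working modulo $[N,\Pi]$ lets us avoid keeping track of framings. This costs nothing below, since the variable word will always appear inside a commutator.
\end{remark}

\section{A 3-dimensional version of Markov's theorem}\label{sec:markov}

Recall the diagram $\St_n$ from Example \ref{ex:standard}.

\begin{theorem}\label{thm:spine}
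For every sufficiently large $n$, the complex $Y(\St_n)$ is unrecognizable among spines of genus $5n$ trisection diagrams. In particular, the homeomorphism problem for finite $d$-dimensional simplicial complexes is decidable if and only if $d\le2$.
\end{theorem}

We first describe surgery on a loop in terms of diagrams, and show that the result is governed by Theorem \ref{thm:cosets}. We then apply this to an Adian--Rabin family of presentations.

\subsection{Surgery diagrams}\label{sec:surgery}

Let $(\Sigma;\alpha,\beta,\gamma)$ be an oriented trisection diagram of genus $g\geq2$, and adopt Notation \ref{not:main}. Remove the interiors of $D_1,D_2,D_3$ and glue in a pair of pants $Q$, so as to obtain an oriented surface $\Sigma'$ of genus $g+2$. Close up $a,b,c$ by three disjoint arcs in $Q$, and call the resulting simple closed curves $\hat a,\hat b,\hat c$. Set
\[\alpha'=\alpha\cup\{\hat a,d_3\},\qquad \beta'=\beta\cup\{\hat b,d_1\},\qquad \gamma'=\gamma\cup\{\hat c,d_2\}.\]
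Compressing $\Sigma'$ along $d_3$ gives $\Sigma$ with a tube from $d_1$ to $d_2$. Compressing further along $\hat a$ gives $\Sigma$, with $E$ replaced by another disk. So $\alpha'$ is a cut system, and likewise so are $\beta'$ and $\gamma'$.

The group $B$ acts on $\Sigma'$, by the identity on $Q$. For $\phi\in P_2$, define
\[\D(\phi)=(\Sigma';\phi(\alpha'),\beta',\gamma').\]

\begin{lemma}\label{lem:diagram}
For every $\phi\in P_2$, the tuple $\D(\phi)$ is a trisection diagram. Its spine has fundamental group $G/\ncl{\rho(t_2(\phi))}$.
\end{lemma}

\begin{proof}
Suppose that a curve $d$ in one system of a Heegaard diagram meets the other system in exactly one point. By handle cancellation, we may compress the surface along $d$ and discard both $d$ and the curve it meets, without changing the 3-manifold.

Consider the pair $(\phi(\alpha'),\beta')$. The curve $d_1\in\beta'$ meets $\phi(\alpha')$ in one point, which lies on $\phi(\hat a)$. The curve $d_3\in\phi(\alpha')$ meets $\beta'$ in one point, which lies on $\hat b$. Cancelling both pairs leaves $(\Sigma;\phi(\alpha),\beta)$. Since $\phi$ is isotopic to the identity on $\Sigma$, this presents the same manifold as $(\Sigma;\alpha,\beta)$.

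For $(\beta',\gamma')$, cancel $d_2$ with $\hat b$ and $d_1$ with $\hat c$. For $(\gamma',\phi(\alpha'))$, cancel $d_3$ with $\hat c$ and $d_2$ with $\phi(\hat a)$. In each case we recover the corresponding original pair up to isotopy, so $\D(\phi)$ is a trisection diagram.

To compute the fundamental group, first attach disks to $\Sigma'$ along $d_1,d_2,d_3$. The result is the union of $\Sigma$ and a 2-sphere along three disjoint disks, and its group is $\pi_1(\Sigma)*F_2$. The relations $\hat b$ and $\hat c$ eliminate the two free generators, after which $\phi(\hat a)$ becomes $\ell(\phi)$. The curves $\phi(\alpha),\beta,\gamma$ reduce $\pi_1(\Sigma)$ to $G$. Now apply Lemma \ref{lem:loop}.
\end{proof}

\begin{lemma}\label{lem:extend}
Elements of $A_\alpha$, $A_\beta$ and $A_\gamma$ extend over $H_{\alpha'}$, $H_{\beta'}$ and $H_{\gamma'}$, respectively.
\end{lemma}

\begin{proof}
We check the generators of $A_\alpha$; the other two cases are the same.

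An element of $P_3$ fixes $d_3$, so we extend it by the identity over the disk that $d_3$ bounds in $H_{\alpha'}$. Cut along this disk. The new boundary is the union of $\Sigma\setminus(D_1\cup D_2)$ and an annulus. The induced map on it is isotopic to the identity, by the definition of $P_3$. Hence it extends over the cut manifold. (In other words, the map slides one foot of the 1-handle dual to $d_3$.)

An element of $\Pi$ fixes $\hat a$ and $d_3$. Extend it by the identity over the disks that they bound, and cut along both. The new boundary is the union of $\Sigma\setminus E$ and a disk, and the induced map is again isotopic to the identity.

Finally, each $\kappa\in\alpha$ bounds a disk in $H_{\alpha'}$, so $\lambda_\kappa$ extends by Lemma \ref{lem:pants}.
\end{proof}

\begin{proposition}\label{prop:equivalent}
Let $\phi,\phi'\in P_2$. If $t_2(\phi)$ and $t_2(\phi')$ agree modulo $[N,\Pi]$, then $\D(\phi)$ and $\D(\phi')$ are equivalent, preserving orientation.
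\end{proposition}

\begin{proof}
Write $\phi'=\psi\phi\chi$ as in Theorem \ref{thm:cosets}. By Lemma \ref{lem:extend}, the systems $\chi(\alpha')$, $\psi(\beta')$ and $\psi(\gamma')$ determine the same handlebodies as $\alpha'$, $\beta'$ and $\gamma'$. So $\psi$ is an equivalence from $\D(\phi)$ to $\D(\phi')$.
\end{proof}

\subsection{The reduction}

By the Novikov--Boone theorem, there is a finitely presented group $J$ with unsolvable word problem. Let $x_1,\dots,x_m$ be its generators. Let $\Gamma$ be the quotient of $J*\langle p,q,r\rangle$ by the relations
\begin{align*}
p^{-1}qp&=r^{-1}q^{-1}rqr,\\
p^{-2}q^{-1}pqp^2&=r^{-2}q^{-1}rqr^2,\\
p^{-(3+i)}x_iq\,p^{3+i}&=r^{-(3+i)}q\,r^{3+i}\qquad(1\le i\le m).
\end{align*}
Set $u=p^3r^{-3}q^{-1}r^3p^{-3}$. For a word $w$ in the $x_i$, let
\[L_w=\Gamma/\ncl{[w,q]\,u}.\]
This is the form of the Adian--Rabin construction given in \cite[Section 3]{Mil}. We include the short proof of its main property.

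\begin{lemma}\label{lem:rabin}
The group $L_w$ is trivial if and only if $w=1$ in $J$.
\end{lemma}

\begin{proof}
The added relation can be written as $p^{-3}[w,q]p^3=r^{-3}qr^3$. If $w=1$, it gives $q=1$. The other relations then give $r=1$, $p=1$ and $x_i=1$ in turn.

If $w\ne1$, then $[w,q]$ and each $x_iq$ have infinite order in $J*\langle q\rangle$. By the normal form theorem for free products, $q$ and the left sides of all the relations freely generate a subgroup of $J*\langle p,q\rangle$. Similarly, $q$ and the right sides freely generate a subgroup of $\langle q,r\rangle$. So $L_w$ is the amalgamated product of these two groups along a free subgroup, and it is nontrivial.
\end{proof}

\begin{proposition}\label{prop:family}
For every sufficiently large $n$, there is an algorithm that assigns to each word $w$ an oriented trisection diagram $\D_w$ of genus $5n$, with the following properties.
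\begin{itemize}
\item If $w=1$ in $J$, then $\D_w$ is equivalent to $\St_n$, preserving orientation.
\item If $w\ne1$ in $J$, then $Y(\D_w)$ is not simply connected.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a closed oriented 4-manifold with fundamental group $\Gamma$, and a trisection diagram for it of genus at least two. We apply Section \ref{sec:surgery} to this diagram, so that $G=\Gamma$. The map $\rho\circ t_2:P_2\to\Gamma$ is onto. Fix elements $\xi_1,\dots,\xi_m,\eta,\upsilon\in P_2$ that map to $x_1,\dots,x_m,q,u$, and set
\[\phi_w=[\,w(\xi_1,\dots,\xi_m),\,\eta\,]\;\upsilon\in P_2.\]
By Lemma \ref{lem:diagram}, the spine of $\D(\phi_w)$ has fundamental group $L_w$.

If $w=1$ in $J$, then $t_2(w(\xi_1,\dots,\xi_m))\in N$. So $t_2(\phi_w)$ and $t_2(\upsilon)$ agree modulo $[N,\Pi]$. By Proposition \ref{prop:equivalent}, the diagram $\D(\phi_w)$ is then equivalent to the fixed diagram $\D(\upsilon)$.

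It remains to replace $\D(\upsilon)$ by $\St_n$. The manifold $X=X(\D(\upsilon))$ is simply connected, by Lemma \ref{lem:rabin} applied to the empty word. The intersection form of $X\#\CP\#\CPbar$ is odd and indefinite, and hence diagonalizable. By Wall's theorem \cite{Wal}, closed simply connected smooth 4-manifolds with isomorphic forms become diffeomorphic after connected sums with copies of $S^2\times S^2$. Also, $\CP\#(S^2\times S^2)\cong\CP\#\CP\#\CPbar$. So the connected sum of $X$ with a suitable simply connected manifold is a connected sum of copies of $\CP$ and $\CPbar$.

By Theorem \ref{thm:background}(b), for each sufficiently large $n$ there is thus a diagram $\E$ of a simply connected manifold such that $\D(\upsilon)\#\E$ is equivalent to $\St_n$, preserving orientation. Set
\[\D_w=\D(\phi_w)\#\E.\]
This diagram has genus $5n$, and the two listed properties follow from the above and Lemma \ref{lem:rabin}.

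All choices were made independently of $w$, and they form a finite amount of data. Once $\xi_i$, $\eta$ and $\upsilon$ are written as products of Dehn twists, one can compute the curves $\phi_w(\alpha')$ from $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spine}]
A triangulation of the spine can be computed from a diagram. Indeed, for each cut system one takes the product of the surface with an interval, attaches 2-handles along the curves, and cones off the resulting sphere.

By Proposition \ref{prop:family}, the complex $Y(\D_w)$ is PL homeomorphic to the simply connected complex $Y(\St_n)$ if $w=1$ in $J$. Otherwise the two are not even homotopy equivalent. An algorithm recognizing $Y(\St_n)$ would therefore solve the word problem in $J$.

The cases $d\le2$ and $d\geq4$ of the last statement are contained in \cite{Whi,OWW} and \cite{Mar}.
\end{proof}

\subsection{Other applications}

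\begin{corollary}\label{cor:trisections}
Let $n$ be sufficiently large, and let $\T$ be any trisection diagram, orientable or not. No algorithm decides whether a trisection diagram of the same genus as $\St_n\#\T$ is equivalent to $\St_n\#\T$. Thus the diffeomorphism problem for trisections is undecidable in a fixed genus, both for orientable and for non-orientable 4-manifolds.
\end{corollary}

\begin{proof}
If $w=1$ in $J$, then $\D_w\#\T$ is equivalent to $\St_n\#\T$. Otherwise, Grushko's theorem shows that the group $L_w*\pi_1(Y(\T))$ of its spine has larger rank than $\pi_1(Y(\T))$, so the diagrams are not equivalent. The last statement follows from Theorem \ref{thm:background}(a), whose non-orientable case is due to Miller and Naylor.
\end{proof}

By a theorem of Alexander \cite{Ale}, any two PL homeomorphic finite complexes are related by stellar subdivisions and their inverses.

\begin{corollary}
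The number of such moves needed to relate two PL homeomorphic 3-complexes is not bounded by any computable function of their numbers of simplices.
\end{corollary}

\begin{proof}
With such a bound, a finite search would decide whether $Y(\D_w)$ is PL homeomorphic to $Y(\St_n)$.
\end{proof}

\section{Bridge trisections and collapsible complexes}\label{sec:collapsible}

In this section, the group with unsolvable word problem appears as the fundamental group of the complement of a graph. The graph is marked inside a contractible complex by attaching 2-cells.

\begin{theorem}\label{thm:collapsible}
There is a collapsible 3-dimensional polyhedron in $\R^4$ which is unrecognizable among collapsible 3-dimensional polyhedra in $\R^4$.
\end{theorem}

\subsection{A surface link}

It is known that groups of knotted surfaces can have unsolvable word problem; see \cite{GGS}. We recall a convenient example. By Mihailova's theorem \cite{Mih}, some subgroup $M=\langle h_1,\dots,h_k\rangle$ of $F_2\times F_2$ has undecidable membership problem. Let
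\[J'=\langle\, F_2\times F_2,\ t\mid h_ith_i^{-1}=t,\ 1\le i\le k\,\rangle,\qquad G=J'*\langle s\rangle.\]
By Britton's lemma, an element $v\in F_2\times F_2$ commutes with $t$ if and only if $v\in M$. So $J'$ has unsolvable word problem.

Each defining relation of $G$, including those of $F_2\times F_2$, says that a generator equals a conjugate of a generator. Any group with such a presentation is $\pi_1(S^4\setminus F)$ for a closed, possibly disconnected, smooth surface $F\subset S^4$. One takes an unknotted sphere for each generator and adds a tube for each relation; see \cite{Sim}.

By a theorem of Meier and Zupan \cite{MZ}, we may put $F$ in bridge position with respect to the genus zero trisection of $S^4$. The spine of this trisection consists of three 3-balls $V_\alpha,V_\beta,V_\gamma$ with a common boundary sphere. The surface $F$ meets these balls in trivial tangles $Z_\alpha,Z_\beta,Z_\gamma$, and it meets each 4-dimensional sector in boundary-parallel disks.

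Choose a disk $S$ in the common sphere whose interior contains all endpoints of the tangles. Let $V$ be the space obtained by gluing the three balls along $S$ only. Thus $V$ is the product of a disk and a tripod. It contains the trivalent graph
\[Z=Z_\alpha\cup Z_\beta\cup Z_\gamma.\]

Let $\Sigma$ be $S$ with a small open disk removed around each endpoint, so that $\chi(\Sigma)<0$. Choose disjoint arcs in $S$ parallel to the strands of $Z_\alpha$, and let $\alpha\subset\Sigma$ consist of the boundaries of their regular neighborhoods. Define $\beta$ and $\gamma$ similarly. Each curve of $\alpha$ bounds a disk in $V_\alpha\setminus Z_\alpha$, and $\pi_1(V_\alpha\setminus Z_\alpha)=\pi_1(\Sigma)/\ncl{\alpha}$. The complement of boundary-parallel disks in a 4-ball has the same fundamental group as the complement of their boundary in the 3-sphere. So van Kampen's theorem gives
\[\pi_1(V\setminus Z)=\pi_1(\Sigma)/\ncl{\alpha,\beta,\gamma}=\pi_1(S^4\setminus F)=G.\]
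We adopt Notation \ref{not:main} for $(\Sigma;\alpha,\beta,\gamma)$, and extend maps of $\Sigma$ over $S$ by the identity.

\subsection{The complexes}

Fix a collar of $S$ in each ball, in which the tangle and the disks bounded by the curves are vertical. Extend $a$ radially to the centers of $D_1$ and $D_2$. Push its interior into the collar over $E$ in $V_\alpha$, to obtain a properly embedded arc $\bar a$ that is vertical near its ends. Define $\bar b\subset V_\beta$ and $\bar c\subset V_\gamma$ in the same way.

A \emph{fin} on an arc is a 2-disk attached to that arc along an arc in its boundary. Let $V_\alpha^+$ be $V_\alpha$ with one fin on $\bar a$ and one on each strand of $Z_\alpha$. Define $V_\beta^+$ and $V_\gamma^+$ similarly.

\begin{definition}
For $\phi\in P_2$, glue $V_\beta^+$ to $V_\gamma^+$ along $S$ by the identity. Then attach $V_\alpha^+$, identifying each point $x$ in its copy of $S$ with $\phi(x)$. We call the result $K(\phi)$.
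\end{definition}

An isotopy of $\Sigma$ that fixes $\partial\Sigma$ and the $D_i$ extends across a thin collar in which all of the arcs are vertical. So $K(\phi)$ depends only on the mapping class of $\phi$.

\begin{lemma}\label{lem:geometry}
The polyhedron $K(\phi)$ is collapsible and PL embeds in $\R^4$. If it is homeomorphic to $K(\id)$, then $\rho(t_2(\phi))=1$.
\end{lemma}

\begin{proof}
Since $\phi$ is trivial in $\Mod(\Sigma)$, it extends across the collar to a homeomorphism $\Phi$ of $V_\alpha$ that fixes $Z_\alpha$. Using $\Phi$, we identify $K(\phi)$ with $V$ together with fins on the edges of $Z$ and on the three arcs of the simple closed curve
\[\Lambda_\phi=\Phi(\bar a)\cup\bar b\cup\bar c\subset V\setminus Z.\]
This curve is homotopic in $V\setminus Z$ to $\ell(\phi)$. Each fin collapses to its arc, and $V$ is collapsible. So $K(\phi)$ is collapsible.

Embed $V$ in $\R^2\times\R^2$ as the product of $S$ with a planar tripod. For each of the three balls, let $\mathbf n$ be a vector in the second factor normal to the corresponding leg, and let $h$ be the distance from $S$. Realize the fin on an arc $\kappa$ in this ball as
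\[\{x+y\mathbf n : x\in\kappa,\ 0\le y\le\varepsilon h(x)\}.\]
Fins on the same ball are disjoint, since their arcs are. For small $\varepsilon>0$, fins on different balls lie in thin wedges that meet only along $S$. This embeds $K(\phi)$ in $\R^4$.

For the last statement, note that $V$ is the set of points at which $K(\phi)$ has local dimension three. The closure of its complement meets $V$ in $Z\sqcup\Lambda_\phi$. Since $Z$ is trivalent, $\Lambda_\phi$ is the only component of this graph that is a circle. A homeomorphism $K(\phi)\to K(\id)$ therefore restricts to a homeomorphism of $V\setminus Z$ that takes $\Lambda_\phi$ to $\Lambda_{\id}$. The latter curve is null-homotopic, so the former is too. By Lemma \ref{lem:loop}, $\rho(t_2(\phi))=1$.
\end{proof}

\begin{lemma}\label{lem:pages}
If $\phi\in P_2$ and $t_2(\phi)\in[N,\Pi]$, then $K(\phi)$ is PL homeomorphic to $K(\id)$.
\end{lemma}

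\begin{proof}
We first show that each generator of $A_\alpha$ extends to a homeomorphism of $V_\alpha$ that preserves $\bar a$ and each strand of $Z_\alpha$.
\begin{itemize}
\item An element of $P_3$ is isotopic to the identity relative to $\partial\Sigma\cup D_1\cup D_2$. Extend it by this isotopy across a collar so thin that $\bar a$ is vertical there.
\item An element of $\Pi$ fixes $E$. Extend it as a product over a smaller collar that contains $\bar a$. In the rest of the collar, use an isotopy to the identity relative to $\partial\Sigma$.
\item For $\kappa\in\alpha$, both the pair of pants defining $\lambda_\kappa$ and the disk bounded by $\kappa$ miss $\bar a\cup Z_\alpha$. Apply Lemma \ref{lem:pants}.
\end{itemize}
These homeomorphisms extend over the fins. So every element of $A_\alpha$ extends over $V_\alpha^+$, and similarly for $\beta$ and $\gamma$.

By Theorem \ref{thm:cosets}, we have $\phi=\psi\chi$ with $\psi\in A_\beta\cap A_\gamma$ and $\chi\in A_\alpha$. The extension of $\chi$ over $V_\alpha^+$ and the extensions of $\psi^{-1}$ over $V_\beta^+$ and $V_\gamma^+$ fit together to give a PL homeomorphism $K(\phi)\to K(\id)$.
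\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapsible}]
Fix elements $\xi_1,\dots,\xi_5,\eta\in P_2$ that map under $\rho\circ t_2$ to the five generators of $J'$ and to $s$. For a word $w$ in the generators of $J'$, set
\[\phi_w=[\,w(\xi_1,\dots,\xi_5),\,\eta\,].\]
Represent these six fixed maps by PL homeomorphisms with rational data. Since $K(\phi_w)$ is obtained by gluing three fixed polyhedra, we can then compute a triangulation of it from $w$. An embedding in $\R^4$ exists by Lemma \ref{lem:geometry}, so one with rational vertices can be found by search.

If $w=1$ in $J'$, then $t_2(\phi_w)\in[N,\Pi]$. So $K(\phi_w)$ is PL homeomorphic to $K(\id)$ by Lemma \ref{lem:pages}. If $w\ne1$ in $J'$, then $\rho(t_2(\phi_w))=[w,s]$ is nontrivial in $J'*\langle s\rangle$. So $K(\phi_w)$ is not homeomorphic to $K(\id)$ by Lemma \ref{lem:geometry}. Since $J'$ has unsolvable word problem, $K(\id)$ is unrecognizable.
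\end{proof}

Both constructions use three 3-dimensional sheets meeting along a surface, which cannot happen in $\R^3$. This leaves a natural question.

\begin{question}
Is the homeomorphism problem decidable for compact polyhedra in $\R^3$?
\end{question}

\end{document}
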